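# The second moment of cubic Dirichlet L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally an asymptotic formula for the mean square of $L(\frac12,\chi)$ over primitive cubic Dirichlet characters of conductor at most $Q$. The main term has order $Q\log Q$; the previous unconditional upper bound was $Q^{6/5+\varepsilon}$. We deduce the mean value of $\zeta_F(\frac12)$ over cyclic cubic fields $F$, and that $\gg Q/\log Q$ of the central values are non-zero.

## 1. Introduction

Let $\mathcal C$ be the set of primitive Dirichlet characters of order 3, and let $q_\chi$ be the conductor of $\chi$. Write $\mathcal C=\mathcal C_1\sqcup\mathcal C_9$ according as $3\nmid q_\chi$ or $9\mid q_\chi$. There are $\asymp Q$ such characters with $q_\chi\le Q$. All sums over $\chi$ below are over $\mathcal C$. Put
$$S(K,t)=\sum_{q_\chi\le K}|L(\tfrac12+it,\chi)|^2 .$$

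### Previous results

Baier and Young [BY, Theorem 1.1] proved that, for $W\in C_c^\infty(0,\infty)$,
$$\sum_{\chi\in\mathcal C_1}L(\tfrac12,\chi)W(q_\chi/Q)=c_0Q\int_0^\infty W+O(Q^{37/38+\varepsilon}),\qquad c_0>0. \tag{1.1}$$
They also proved that $S(Q,t)\ll (Q(1+|t|))^{6/5+\varepsilon}$, and that $L(\frac12,\chi)\neq0$ for $\gg Q^{6/7-\varepsilon}$ characters with $q_\chi\le Q$. To my knowledge, these are the best unconditional results on the second moment and on non-vanishing in this family. For recent work on the first moment, see [Sec]. Under GRH, Gao and Zhao [GZ] determined the order of magnitude of the moments, and shifted moments are bounded in [Shf]. I know of no asymptotic formula for the second moment even under GRH.

Second moment asymptotics are known for cubic *Hecke* L-functions over fields containing the cube roots of unity. These are due to David, de Faveri, Dunn and Stucky [DFDS], Diaconu, Ion, Paşol and Popa [DIPP], and de Faveri [dF]. For function fields, see [GR].

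The family over $\mathbb Q$ has an extra difficulty. Its characters are parametrized by Eisenstein integers of norm up to $Q$. The rational integers $n\le Q^{1/2}$ in the approximate functional equation also have norm up to $Q$. Poisson summation over the family therefore returns a sum of the same length.

### New results

Put $r_p=(1+p^{-3/2})/(1-p^{-3/2})$ and
$$\mathfrak a=\prod_{p\equiv2\ (3)}\Big(1-\frac1{p^2}\Big)r_p\prod_{p\equiv1\ (3)}\Big(1-\frac1p\Big)^2\Big(r_p+\frac2p-\frac2{p^2}\Big),\qquad c_1=\frac{2\pi r_3\,\mathfrak a}{9\sqrt3},\qquad c_9=\frac{8\pi\,\mathfrak a}{243\sqrt3}.$$
In the following statements $Q$ is large and $C$ is an absolute constant. No hypothesis is assumed.

**Theorem 1.** For $W\in C_c^\infty(0,\infty)$ and $j\in\{1,9\}$,
$$\sum_{\chi\in\mathcal C_j}|L(\tfrac12,\chi)|^2\,W\Big(\frac{q_\chi}Q\Big)=c_j\,Q\log Q\int_0^\infty W+O_W\big(Q(\log Q)^{5/6}(\log\log Q)^C\big).$$

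**Theorem 2.** (a) For all real $t$,
$$S(Q,t)\ll Q\log Q\,(\log\log Q)^C(1+|t|)^4 .$$
(b) For $0<|t|\le\log\log Q$,
$$\sum_{Q/2<q_\chi\le Q}|L(\tfrac12+it,\chi)L(\tfrac12-it,\chi)|\ll(1+|t|^{-1/2})\,Q(\log Q)^{5/6}(\log\log Q)^C .$$

**Corollary 3.** (a) $S(Q,0)\sim(c_1+c_9)Q\log Q$. Equivalently, as $F$ runs over cyclic cubic fields,
$$\sum_{\operatorname{disc}F\le X}\zeta_F(\tfrac12)\sim\tfrac14(c_1+c_9)\,\zeta(\tfrac12)\,X^{1/2}\log X .$$
(b) $L(\frac12,\chi)\ne0$ for $\gg Q/\log Q$ characters $\chi\in\mathcal C$ with $q_\chi\le Q$.

### Method

We follow the strategy of Ng, Shen and Wong [NSW] for the eighth moment of $\zeta$, which builds on Soundararajan and Young [SY]. One shortens the approximate functional equation slightly and evaluates the shorter sum. The discarded part is an integral of shifted moments, and it is small because the values at $\frac12+it$ and $\frac12-it$ decorrelate.

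In [NSW] the shifted moment bound needs the Riemann hypothesis. Here Theorem 2(b) supplies it unconditionally. Its proof has three ingredients.

1. For a rational prime $p\ne3$, the function $\alpha\mapsto(\alpha/p)_3$ is constant on punctured lines in $\mathbb Z[\omega]/p$, and so is its own Fourier transform. Poisson summation thus leads back to cubic Dirichlet L-functions.
2. Multiplying $\alpha$ by a rational prime barely changes its character. This lets us adapt Xiannan Li's inflation argument for quadratic twists [Li], and gives a self-improving inequality for $S(K,t)$.
3. The two shifts are separated by a truncated exponential, as in Radziwiłł and Soundararajan [RS].

## 2. Preliminaries

Throughout, $\mathcal L=\log Q$ and $\lambda=\log\log Q$. We write $A\lesssim B$ for $|A|\ll\lambda^CB$ with $C$ absolute. Implied constants depend at most on $W$. We put $\langle y\rangle=1+|y|$, $\tau=\langle t\rangle$ and $e(x)=e^{2\pi ix}$. The number of distinct prime factors of $n$ is $\nu(n)$.

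### Characters

Let $\omega=e(1/3)$ and $\mathcal O=\mathbb Z[\omega]$. Call $\alpha\in\mathcal O$ *primitive* if no rational integer $>1$ divides it. For $\alpha\in\mathcal O$, define a completely multiplicative function $\psi_\alpha$ on $\mathbb N$ by
$$\psi_\alpha(p)=\Big(\frac\alpha p\Big)_3\quad(p\ne3),\qquad \psi_\alpha(3)=\begin{cases}(3/\alpha)_3&\alpha\equiv\pm1\pmod 3,\\0&\text{otherwise.}\end{cases}$$
We use the following consequences of cubic reciprocity and its supplements (see [BY, §2.1]).

**(C1)** The value $\psi_\alpha(p)$ depends only on $\alpha \bmod p$, or on $\alpha\bmod 9$ if $p=3$. For $r\in\mathbb Z$ we have $\psi_{r\alpha}(n)=\psi_\alpha(n)\mathbf 1_{(r,n)=1}$.

**(C2)** Let $\mathbb E$ denote the mean over $\alpha\in\mathcal O$ of a periodic function, extended to uniform limits. Under $\mathbb E$ the variables $\psi_\alpha(p)$ are independent. Each vanishes with probability $O(1/p)$ and is otherwise uniform on $\{1,\omega,\omega^2\}$. In particular, $\mathbb E\,\psi_\alpha(m)\overline{\psi_\alpha}(n)=0$ unless $m/n$ is a rational cube.

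**(C3)** Write $\alpha\neq0$ as $\pm\omega^j(\sqrt{-3})^l\alpha_0$ with $\alpha_0\equiv1 \pmod 3$. For $3\nmid n$,
$$\psi_\alpha(n)=\omega^{j(n^2-1)/3}(n/\alpha_0)_3 .$$
The function $\psi_\alpha$ is a Dirichlet character; let $\chi_\alpha\in\mathcal C\cup\{1\}$ be the primitive character inducing it. The component of $\chi_\alpha$ at 3 is the $j$th power of a cubic character mod 9. At a split prime $p=\pi\bar\pi$ with $\pi^a\bar\pi^b\,\|\,\alpha$, the component is induced by $(\cdot/\pi)_3^{a-b}$. At inert primes it is trivial.

**(C4)** If $|\alpha|^2$ is squarefree and prime to 3, then $\psi_\alpha=\chi_\alpha$. These $\alpha$ cover $\mathcal C\cup\{1\}$ exactly twice. The conductor is $|\alpha|^2$ if $\alpha\equiv\pm1\pmod 3$, and $9|\alpha|^2$ otherwise.

For $\alpha\ne0$ put $k_\alpha=|\alpha|^2/q'$, where $q'$ is the prime-to-3 part of the conductor of $\chi_\alpha$. This is an integer, and $\psi_\alpha(p)=\chi_\alpha(p)$ for $p\nmid k_\alpha$.

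By (C3), a primitive $\kappa$ with $\chi_\kappa=1$ has the form $\gamma^3$ or $\sqrt{-3}\,\gamma^3$. Hence
$$\sum_{\kappa\text{ primitive},\ \chi_\kappa=1}8^{\nu(k_\kappa)}|\kappa|^{-1}<\infty. \tag{2.1}$$

**Lemma 4.** Let $\chi\in\mathcal C$. The sum $\sum_{\chi_\alpha=\chi}8^{\nu(k_\alpha)}k_\alpha^{-\sigma}$ is $O(1)$ if $\sigma\ge2$. It is $O(\lambda^8)$ if $\sigma\ge1-1/\lambda$ and $q_\chi\le Q^{10}$.

*Proof.* By (C3) the sum is twice an Euler product. At a prime $p\neq3$ dividing $q_\chi$, the permitted pairs $(a,b)$ are, up to symmetry, $(1,0),(0,2),(2,1),\dots$. The local factor is therefore $1+8p^{-\sigma}+O(p^{-2\sigma})$. At $p\nmid3q_\chi$ it is $1+O(p^{-2\sigma})$, and at 3 it is $O(1)$. So the sum is $\ll\exp(8\sum_{p\mid q_\chi}p^{-\sigma})$, which proves the first claim.

In the second case $q_\chi$ has $O(\mathcal L)$ prime factors, and those exceeding $\mathcal L$ contribute $O(1)$ to $\sum p^{-\sigma}$. For $p\le\mathcal L$ we have $p^{-\sigma}\le p^{-1}(1+O(\lambda^{-1}\log p))$. These primes contribute at most $\log\lambda+O(1)$. ∎

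### The quantity to be bounded

By (C4) and the convexity bound $|L(\frac12+it,\chi)|^2\ll(q_\chi\tau)^{3/5}$,
$$S(K,t)\ll K^{8/5}\tau^{3/5}. \tag{2.2}$$
Hence the number
$$\mathfrak B=1+\sup_{K\ge1,\ t\in\mathbb R}\frac{S(K,t)}{K(1+K/Q)\tau^4}$$
is finite. In §4 we show that $\mathfrak B\lesssim\mathcal L$. No implied constant will depend on $\mathfrak B$.

Put $L^\flat(s,\chi)=L(s,\chi)/L(2s,\bar\chi)$. Since $\chi^2=\bar\chi$, its Euler product is $\prod_p(1+\chi(p)p^{-s})$. For $\Re s\ge1$ and $\chi\in\mathcal C$ we have the classical bounds [MV, Theorems 6.7 and 11.4]
$$1/\zeta(s)\ll\log(2+|\Im s|),\qquad 1/L(s,\chi)\ll\log(q_\chi\langle\Im s\rangle). \tag{2.3}$$
There is no exceptional zero, because $\chi$ is not real.

**Lemma 5.** For $K\ge1$ and real $t$,
$$\sum_{q_\chi\le K}|L^\flat(\tfrac12+it,\chi)|^2\ll\mathfrak B\,K(1+K/Q)\,\tau^5(\log\log100K)^2 .$$

*Proof.* Put $D=\log(100K\tau)$ and $s_0=2+2it$. Call $\chi$ bad if $L(s,\bar\chi)$ has a zero with $|s-s_0|\le1.01$. Montgomery's density theorem [Mo, Theorem 12.2] states that, for $\sigma\ge4/5$,
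$$\sum_{q\le K}\ \sideset{}{^*}\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll(K^2T)^{2(1-\sigma)/\sigma}(\log KT)^{14},$$
where the inner sum is over all primitive characters. Taking $\sigma=0.99$ shows that $O((K\tau)^{1/10})$ characters are bad. By convexity and (2.3), they contribute $O(K\tau)$.

For the other characters we use Littlewood's argument. The partial fraction formula for $L'/L$ gives $L'/L(s,\bar\chi)\ll D$ on $|s-s_0|\le1.005$. With $\eta=1/(2\log D)$, the Dirichlet series gives $L'/L\ll1/\eta$ on $|s-s_0|\le1-\eta$. By the three circles theorem,
$$L'/L(s,\bar\chi)\ll\eta^{-1}D^{O(\eta)}\ll\eta^{-1}\qquad(|s-s_0|\le1).$$
Integrating horizontally gives $|L(1+2it,\bar\chi)|\asymp|L(1+\eta+2it,\bar\chi)|\gg\eta$. These characters therefore contribute $O(S(K,t)\log^2D)$. ∎

## 3. Poisson summation over the family

A *weight of length $Y$* is a function
$$\Phi(x)=\frac1{2\pi i}\int_{(6)}\phi(z)x^{-z}\,dz,$$
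where the *kernel* $\phi$ is holomorphic on $\frac12\le\Re z\le6$ and satisfies $\phi(z)\ll Y^{\Re z}e^{-|\Im z|}$ there.

Let $h$ be a positive multiple of 9. A function $f$ on $\mathcal O$ is *admissible mod $h$* if $|f|\le1$, $f$ is periodic mod $h$, and $f(r\alpha)=f(\alpha)$ for all $r\in\mathbb Z$ prime to $h$.

**Proposition 6.** Let $W(x)=e^{-x}$ or $W\in C_c^\infty(0,\infty)$. Let $1\le Y\le X\le Q^{10}$ and $\theta\in\mathbb R$. Let $f$ be admissible mod $h$, let $\Phi$ be a weight of length $Y$, and put
$$T_\alpha=\sum_{m,n\ge1}\frac{\psi_\alpha(m)\overline{\psi_\alpha}(n)}{m^{1/2+i\theta}\,n^{1/2-i\theta}}\,\Phi(mn).$$
Then
$$\sum_{\alpha\in\mathcal O}f(\alpha)T_\alpha\,W\Big(\frac{|\alpha|^2}X\Big)=\frac{2\pi X}{\sqrt3}\,\mathbb E[f(\alpha)T_\alpha]\int_0^\infty W+\mathcal E,$$
where
$$\mathcal E\lesssim h^8\Big(\mathfrak BY\Big(1+\frac{Y^2}{XQ}\Big)\langle\theta\rangle^5+\sqrt{XY}\,\frac{\langle\theta\rangle^2}{|\theta|+1/\mathcal L}\Big).$$

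*Proof.* **Step 1: the dual sum.** Put $[a+b\omega,c+d\omega]=ad-bc$. For a periodic function $G$ on $\mathcal O$ and $\xi\in\mathbb Q(\omega)$, put $\widehat G(\xi)=\mathbb E\,G(\alpha)e([\alpha,\xi])$. Poisson summation gives
$$\sum_\alpha G(\alpha)W(|\alpha|^2/X)=X\sum_{\xi\in\mathbb Q(\omega)}\widehat G(\xi)\,W^*(X|\xi|^2),$$
where
$$W^*(|\xi|^2)=\iint_{\mathbb R^2}W(|a+b\omega|^2)\,e(-[a+b\omega,\xi])\,da\,db .$$
This is a radial Schwartz function of $\xi$, with $W^*(0)=\frac{2\pi}{\sqrt3}\int_0^\infty W$. The Mellin transform $\mathcal W(w)$ of $W^*$ is holomorphic for $\Re w>0$ and decays rapidly in vertical strips.

Apply this to $G_{m,n}(\alpha)=f(\alpha)\psi_\alpha(m)\overline{\psi_\alpha}(n)$. The term $\xi=0$ gives the main term. Every $\xi\neq0$ is uniquely $\rho\kappa$ with $\rho\in\mathbb Q_{>0}$ and $\kappa$ primitive. Thus
$$\mathcal E=\frac X{(2\pi i)^2}\sum_{\kappa\text{ primitive}}\int_{(2)}\int_{(6)}\mathcal W(w)\,\phi(z)\,(X|\kappa|^2)^{-w}D_\kappa\,dz\,dw, \tag{3.1}$$
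where
$$D_\kappa=\sum_{m,n,\rho}\frac{\widehat G_{m,n}(\rho\kappa)}{m^{1/2+z+i\theta}\,n^{1/2+z-i\theta}\,\rho^{2w}} .$$
Since $\widehat G_{m,n}(\rho\kappa)=0$ unless $hmn\rho\in\mathbb Z$, everything converges absolutely.

**Step 2: factorization.** Put
$$s=z+\tfrac32-2w,\qquad s_1=s+i\theta,\qquad s_2=s-i\theta,$$
and let $\Omega$ be the convex tube
$$\Re w>\tfrac12,\qquad\Re s\ge\tfrac12,\qquad\tfrac12\le\Re z\le6 .$$
Write $\chi=\chi_\kappa$. We claim that $D_\kappa$ continues to $\Omega$ as
$$D_\kappa=\frac{\zeta(2w)}{\zeta(2s)}\,L^\flat(s_1,\chi)L^\flat(s_2,\bar\chi)\,R_\kappa,\qquad R_\kappa\ll h^8\,8^{\nu(k_\kappa)}\frac{q_\chi}{\varphi(q_\chi)}, \tag{3.2}$$
with $R_\kappa$ holomorphic.

Write $G_{m,n}=G_{(h)}\prod_{p\nmid h}G_p$. Here $G_{(h)}$ contains $f$ and the primes dividing $h$, and
$$G_p(\alpha)=\psi_\alpha(p)^a\,\overline{\psi_\alpha}(p)^b\qquad(p^a\|m,\ p^b\|n).$$
Let $\rho_h=\prod_{p\mid h}p^{v_p(\rho)}$. By partial fractions, $\rho\equiv u_h\rho_h+\sum_{p\nmid h}u_pp^{v_p(\rho)}\pmod{\mathbb Z}$, with integers $u_h$ and $u_p$ prime to $h$ and $p$ respectively. Only primes with $v_p(\rho)<0$ need be included in this sum. By (C1) and admissibility, multiplication by these units does not change the respective Fourier coefficients. The Chinese remainder theorem therefore gives
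$$\widehat G_{m,n}(\rho\kappa)=\widehat G_{(h)}(\rho_h\kappa)\prod_{p\nmid h}\widehat G_p(p^{v_p(\rho)}\kappa).$$
So $D_\kappa=D_{(h)}\prod_{p\nmid h}D_p$. The function $G_{(h)}$ has period $h$, and $2\Re w\le7$ on $\Omega$. Hence, trivially,
$$|D_{(h)}|\le h^7\prod_{p\mid h}(1-1/p)^{-3}.$$

Now let $p\nmid h$. The coefficient $\widehat G_p(p^v\kappa)$ vanishes for $v\le-2$. For $v\ge0$ it equals $\mathbb EG_p$, which vanishes unless $a\equiv b\pmod 3$. For $v=-1$ it vanishes if $a=b=0$.

In the remaining case, $G_p$ vanishes at 0 and is constant on each of the $p+1$ punctured lines in $\mathcal O/p=\mathbb F_p^2$. Summing line by line gives
$$\widehat G_p(\kappa/p)=p^{-2}\Big(p\,G_p(\kappa)-\sum_{\text{lines}}G_p\Big).$$
This is $G_p(\kappa)/p$ if $a\not\equiv b\pmod3$, and it is always $O(1/p)$.

On $\Omega$ we have $|p^{-1/2-z}|\le p^{-1}$ and $|p^{2w-1}p^{-1/2-z}|=|p^{-s}|\le p^{-1/2}$. So the terms with $a+b\ge2$ contribute $O(p^{-3/2})$ to $D_p$. Writing $x=\psi_\kappa(p)p^{-s_1}$ and $y=\overline{\psi_\kappa}(p)p^{-s_2}$, we obtain
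$$D_p=\frac1{1-p^{-2w}}+x+y+O(p^{-3/2})=\frac{(1+x)(1+y)(1-xy)}{1-p^{-2w}}\big(1+O(p^{-3/2})\big).$$

Compare this with the Euler factors in (3.2). Apart from the factor $1+O(p^{-3/2})$, they agree if $p\nmid hk_\kappa q_\chi$. A prime dividing $q_\chi$ costs at most $(1-1/p)^{-1}$. A prime dividing $k_\kappa$ costs at most $(1-p^{-1/2})^{-2}(1-1/p)^{-1}$, which is at most 8 for $p\ge5$. The primes dividing $h$ cost $h^7O(1)^{\nu(h)}\ll h^8$ in total. This proves (3.2).

**Step 3: the terms with $\chi_\kappa\neq1$.** By (2.3), $D_\kappa$ is holomorphic on $\Omega$ and grows polynomially on vertical lines. We may therefore move the contours to $\Re s=\frac12$ and $\Re w=\sigma$, for any $\sigma\in[\frac34,3]$. There $\Re z=2\sigma-1$, and
$$X^{1-\sigma}Y^{2\sigma-1}=YK_0^{\sigma-1},\qquad K_0:=Y^2/X\le Q^{10}.$$

Group the $\kappa$ according to $K/2<q_{\chi_\kappa}\le K$, with $K$ a power of 2. Take $\sigma=1-1/\lambda$ if $K\le K_0$, and $\sigma=3$ otherwise. Since $|\kappa|^2\ge k_\kappa q_{\chi_\kappa}/9$, Lemma 4 bounds the sum over the $\kappa$ belonging to a given $\chi$. Cauchy's inequality and Lemma 5 bound the sum over $\chi$. The factor $\mathcal W(w)e^{-|\Im z|}$ decays rapidly in both $\Im w$ and $\Im s$. So the block contributes
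$$\lesssim h^8\,\mathfrak BY\langle\theta\rangle^5\,(K_0/K)^{\sigma-1}(1+K/Q)(\log\log100K)^3 .$$

For the small blocks, $\sum_{K\le K_0}(K/K_0)^{1/\lambda}\ll\lambda$. For the large blocks,
$$(K_0/K)^2(1+K/Q)\le(K_0/K)(1+K_0/Q).$$
Summing over $K$ gives the first term in the bound for $\mathcal E$.

**Step 4: the terms with $\chi_\kappa=1$.** Put $\delta=1/\mathcal L$. Move to $\Re w=\frac12+\delta$ and $\Re s=1+\delta$, crossing no pole. There $\Re z=\frac12+3\delta$, so $X^{1-\Re w}Y^{\Re z}\ll\sqrt{XY}$. Also
$$D_\kappa\ll h^8\,8^{\nu(k_\kappa)}|\zeta(2w)\zeta(s_1)\zeta(s_2)|,$$
and the sum over $\kappa$ converges by (2.1).

We use the bound $\zeta(1+\delta+iy)\ll\langle y\rangle^{1/2}\cdot\langle y\rangle/(\delta+|y|)$. The last quotient decreases in $|y|$, and at least one of $|\Im s\pm\theta|$ is $\ge|\theta|$. Hence
$$\zeta(s_1)\zeta(s_2)\ll\frac{\langle\theta\rangle^2\langle\Im s\rangle}{\delta+|\theta|}\sum_\pm\frac{\langle\Im s\pm\theta\rangle}{\delta+|\Im s\pm\theta|}.$$
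The integrations in $s$ and $w$ each cost $O(\lambda)$. This gives the second term. ∎

For a function $\psi$ on $\mathbb N$ and a weight $V$, put
$$A_\psi(V,t)=\sum_{n\ge1}\frac{\psi(n)V(n)}{n^{1/2+it}},\qquad\Delta(V)=\sup_{y\ge1}\sum_{c\ge1}\frac{|V(cy)|^2}c .$$

**Corollary 7.** Let $V$ be a weight of length $N$, with $1\le N^2\le X\le Q^{10}$, and let $f$ be admissible mod $h$. Then
$$\sum_\alpha f(\alpha)|A_{\psi_\alpha}(V,t)|^2e^{-|\alpha|^2/X}-\frac{2\pi X}{\sqrt3}\,\mathbb E\big[f(\alpha)|A_{\psi_\alpha}(V,t)|^2\big]\lesssim h^8\Big(\mathfrak BN^2\Big(1+\frac{N^4}{XQ}\Big)\tau^5+\sqrt X\,N\tau\Big).$$
Moreover, $\mathbb E|A_{\psi_\alpha}(V,t)|^2\ll\Delta(V)$.

*Proof.* Let $v$ be the kernel of $V$. A change of variables gives
$$V(m)\overline{V(n)}=\frac1\pi\int_{\mathbb R}(m/n)^{-i\vartheta}\,\Phi_\vartheta(mn)\,d\vartheta,$$
where $\Phi_\vartheta$ has kernel
$$v(z+i\vartheta)\overline{v(\bar z+i\vartheta)}\ll N^{2\Re z}e^{-|\Im z|-|\vartheta|}.$$
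Apply Proposition 6 with $Y=N^2$ and $\theta=t+\vartheta$, and integrate over $\vartheta$. This proves the first claim.

For the second, (C2) and Cauchy's inequality give
$$\mathbb E|A_{\psi_\alpha}(V,t)|^2\le\sum_{c\text{ cubefree}}\frac1c\Big(\sum_a\frac{|V(ca^3)|}{a^{3/2}}\Big)^2\ll\sum_a\frac1{a^{3/2}}\sum_c\frac{|V(ca^3)|^2}c\ll\Delta(V).\qquad∎$$

## 4. Inflation and the proof of Theorem 2(a)

The next lemma is the analogue of Li's inflation by prime squares [Li].

**Lemma 8.** Let $K\ge1$ and $P\ge2$. Let $V$ be a weight of length $N$, with $1\le N^2\le KP^2\le Q^{10}$. Then
$$\sum_{q_\chi\le K}|A_\chi(V,t)|^2\lesssim(\log P)\Big(KP\Delta(V)+\sqrt K\,N\tau+\frac{\mathfrak BN^2}P\Big(1+\frac{N^4}{KP^2Q}\Big)\tau^5\Big).$$

*Proof.* By (C4), it suffices to bound the sum of $|A_{\psi_\alpha}(V,t)|^2$ over primitive $\alpha$ with $|\alpha|^2\le K$. For a prime $p\in(P,2P]$ put $V_p(x)=V(px)$. This is also a weight of length $N$, and $\Delta(V_p)\le\Delta(V)$. By (C1),
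$$A_{\psi_\alpha}(V,t)=A_{\psi_{p\alpha}}(V,t)+\psi_\alpha(p)p^{-1/2-it}A_{\psi_\alpha}(V_p,t).$$
The elements $p\alpha$ are distinct, because $\alpha$ is primitive. Averaging over $p$ therefore bounds our sum by a constant times
$$\frac{\log P}P\sum_{|\beta|^2\le4KP^2}|A_{\psi_\beta}(V,t)|^2+\frac1P\max_p\sum_{|\beta|^2\le K}|A_{\psi_\beta}(V_p,t)|^2 .$$
Insert the majorant $e^{4-|\beta|^2/X}$ in both sums, with $X=KP^2$, and apply Corollary 7 with $f=1$. ∎

Define
$$g_t(u)=e^{u^2}\pi^{-u/2}\,\frac{\Gamma\big(\frac14+\frac{it+u}2\big)}{\Gamma\big(\frac14+\frac{it}2\big)},\qquad V_{t,N}(x)=\frac1{2\pi i}\int_{(1)}g_t(u)\Big(\frac Nx\Big)^u\frac{du}u,\qquad V'_{t,N}=N\frac{\partial V_{t,N}}{\partial N}.$$
Stirling's formula gives $g_t(u)\ll\tau^{\Re u/2}e^{-|\Im u|}$ for $-\frac14\le\Re u\le6$. So $V_{t,N}$ and $V'_{t,N}$ are weights of length $N^*=N\sqrt\tau$.

Moving to $\Re u=\pm\frac14$ shows that $V_{t,N}(x)-\mathbf 1_{x\le N^*}$ and $V'_{t,N}(x)$ are both $O(\min(x/N^*,N^*/x)^{1/4})$. Hence, for $1\le M\le N$,
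$$\Delta(V_{t,N})\ll\log(2N\tau),\qquad\Delta(V'_{t,N})\ll1,\qquad\Delta(V_{t,N}-V_{t,M})\ll\log(2N/M). \tag{4.1}$$

Cubic characters are even. The approximate functional equation [IK, Theorem 5.3] therefore reads $L(\frac12+it,\chi)=A+\epsilon\bar A$, where $|\epsilon|=1$ and $A=A_\chi(V_{t,\sqrt{q_\chi}},t)$. Thus, for $K/2<q_\chi\le K$,
$$|L(\tfrac12+it,\chi)|\le2|A_\chi(V_{t,\sqrt K},t)|+2\int_{\sqrt{K/2}}^{\sqrt K}|A_\chi(V'_{t,N},t)|\,\frac{dN}N. \tag{4.2}$$

*Proof of Theorem 2(a).* It suffices to prove
$$\mathfrak B\lesssim\mathcal L. \tag{4.3}$$
If $K>Q^3$ or $\tau>Q$, then the quotient defining $\mathfrak B$ is $O(1)$, by (2.2).

Suppose instead that $K\le Q^3$ and $\tau\le Q$, and let $2\tau^3\le P\le Q^{7/2}$. Apply (4.2), (4.1) and Lemma 8 with length $\sqrt{K\tau}$. Do the same with $K/2,K/4,\dots$ in place of $K$, and sum. For an absolute constant $C_0$, this gives
$$\frac{S(K,t)}{K(1+K/Q)}\ll\lambda^{C_0}(\log P)\Big(P\mathcal L+\frac{\mathfrak B\tau^6}P\Big).$$
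Choose $P=\lambda^{C_0+1}\tau^3$, so that $\log P\ll\tau\log\lambda$. Dividing by $\tau^4$ and taking the supremum, we get
$$\mathfrak B\ll\lambda^{2C_0+2}\mathcal L+\frac{\log\lambda}\lambda\,\mathfrak B .$$
Since $\mathfrak B$ is finite, the last term can be absorbed for large $Q$. ∎

## 5. The shifted moment: proof of Theorem 2(b)

In this section $0<|t|\le\lambda$, so $\tau\lesssim1$. Put
$$Z=\exp(\mathcal L^{1/3}),\qquad\ell=2\lceil3\lambda\rceil,\qquad M=Q^{1/2}Z^{-10\ell},\qquad B_\psi(t)=A_\psi(V_{t,M},t).$$

### Reduction to short sums

In (4.2) take $K=Q$, and write $V_{t,\sqrt Q}=V_{t,M}+(V_{t,\sqrt Q}-V_{t,M})$. This gives
$$|L(\tfrac12+it,\chi)|\le2|B_\chi(t)|+\mathcal R_\chi(t),$$
where, by (4.1), the weights occurring in $\mathcal R_\chi(t)$ have $\Delta\lesssim\mathcal L^{1/3}$. Lemma 8 with $P=\mathcal L^{1/3}$, together with (4.3), gives
$$\sum_{Q/2<q_\chi\le Q}\mathcal R_\chi(t)^2\lesssim Q\mathcal L^{2/3}.$$
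Corollary 7 gives $\sum_{q_\chi\le Q}|B_\chi(t)|^2\lesssim Q\mathcal L$. By Cauchy's inequality, the terms involving $\mathcal R_\chi(\pm t)$ contribute $\lesssim Q\mathcal L^{5/6}$ to the shifted moment. It remains to prove
$$\sum_{\alpha\in\mathcal O}|B_{\psi_\alpha}(t)B_{\psi_\alpha}(-t)|\,e^{-|\alpha|^2/Q}\lesssim(1+|t|^{-1/2})\,Q\mathcal L^{5/6}. \tag{5.1}$$

### A mean value in the model

Put $b_p=p^{-it}-p^{it}$ and
$$\mathcal P_\alpha=\Re\sum_{p\le Z}\frac{b_p\psi_\alpha(p)}{\sqrt p}.$$

**Lemma 9.** We have
$$\mathbb E\,|B_{\psi_\alpha}(t)|^2e^{-\mathcal P_\alpha}\lesssim(1+|t|^{-1/2})\mathcal L^{5/6},\qquad\mathbb E\,|B_{\psi_\alpha}(t)|^2e^{\pm2\mathcal P_\alpha}\lesssim\mathcal L^{7/3}.$$

*Proof.* Put $\delta=1/\log Z$ and
$$\mathcal D_t(u)=\sum_{p\le Z}\frac{1-p^{-2it}}{p^{1+u}},\qquad\mathcal V=\Re\,\mathcal D_t(0)=\frac12\sum_{p\le Z}\frac{|b_p|^2}p .$$
For $|\Re u|\le2\delta$, Chebyshev's estimates give
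$$\Re\sum_{p\le Z}p^{-1-u}=\log|\zeta(1+\delta+i\Im u)|+O(1).$$
Together with (2.3), this yields
$$e^{|\Re\mathcal D_{\pm t}(u)|}\lesssim\langle\Im u\rangle\log Z,\qquad e^{-\mathcal V}\lesssim\frac{1+|t|^{-1}}{\log Z}. \tag{5.2}$$

Let $c\in\{-1,2,-2\}$. For $\Re u=\Re u'=1$, define $H$ by
$$\mathbb E\big[L(\tfrac12+it+u,\psi_\alpha)L(\tfrac12-it+u',\overline{\psi_\alpha})\,e^{c\mathcal P_\alpha}\big]=\zeta(1+u+u')H(u,u').$$
By (C2), the left side is an Euler product, and $\mathbb E\psi_\alpha(p)=\mathbb E\psi_\alpha(p)^2=0$. For $\Re u,\Re u'\ge-2\delta$, its factor at $p\le Z$ is
$$1+\frac1p\Big(p^{-it-u}+\frac{cb_p}2\Big)\Big(p^{it-u'}+\frac{c\bar b_p}2\Big)+O(p^{-4/3}).$$
For $p>Z$ the same holds with $b_p$ replaced by 0. So $H$ is holomorphic in this region, and
$$H(u,u')\ll\exp\Big(\frac c2\Re\big(\mathcal D_t(u)+\mathcal D_{-t}(u')\big)+\frac{c^2}2\mathcal V\Big).$$
In particular $H(0,0)\ll e^{(c+c^2/2)\mathcal V}$. For $|\Re u|,|\Re u'|\le2\delta$, (5.2) gives
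$$H(u,u')\lesssim H_0\langle\Im u\rangle\langle\Im u'\rangle,\qquad H_0:=(\log Z)^{|c|+c^2/2}.$$

Now
$$\mathbb E\,|B_{\psi_\alpha}(t)|^2e^{c\mathcal P_\alpha}=\frac1{(2\pi i)^2}\int_{(\delta)}\int_{(\delta)}\zeta(1+u+u')H(u,u')g_t(u)g_{-t}(u')M^{u+u'}\frac{du'\,du}{uu'} .$$
Move $u'$ to the line $\Re u'=-2\delta$. The new integral is $O(M^{-\delta}\mathcal L^{O(1)})=O(1)$. The residue at $u'=-u$ contributes $\lesssim H_0/\delta$, since $\int_{(\delta)}|du|/|u|^2\ll1/\delta$.

In the residue at $u'=0$, move $u$ to $\Re u=-\delta$. The new integral is again $O(1)$. The double pole at $u=0$ gives $H(0,0)\log M$, plus a derivative term that is $\lesssim H_0/\delta$ by Cauchy's estimate. Altogether,
$$\mathbb E\,|B_{\psi_\alpha}(t)|^2e^{c\mathcal P_\alpha}\lesssim\mathcal L\,e^{(c+c^2/2)\mathcal V}+(\log Z)^{1+|c|+c^2/2}.$$
Both claims now follow from (5.2) and $\log Z=\mathcal L^{1/3}$. ∎

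### Proof of (5.1)

Let $E(x)=\sum_{k\le\ell}x^k/k!$. Since $\ell$ is even,
$$\frac d{dx}\big(E(x)E(-x)\big)=\frac{x^\ell}{\ell!}\big(E(x)-E(-x)\big)\ge0\qquad(x\ge0).$$
Hence $E(x)E(-x)\ge1$ and $E(x)>0$ for all real $x$. It follows that
$$2|B_{\psi_\alpha}(t)B_{\psi_\alpha}(-t)|\le|B_{\psi_\alpha}(t)|^2E(-\mathcal P_\alpha)+|B_{\psi_\alpha}(-t)|^2E(\mathcal P_\alpha).$$
Replacing $t$ by $-t$ changes the sign of $\mathcal P_\alpha$. So it suffices to treat the first term.

The function $E(-\mathcal P_\alpha)$ is a linear combination of functions $\psi_\alpha(a)\overline{\psi_\alpha}(b)$ with $ab\le Z^\ell$. These are admissible mod $9ab$, and the absolute values of the coefficients sum to $O(Z^\ell)$. Corollary 7 and (4.3) give
$$\sum_\alpha|B_{\psi_\alpha}(t)|^2E(-\mathcal P_\alpha)\,e^{-|\alpha|^2/Q}\lesssim Q\,\mathbb E\big[|B_{\psi_\alpha}(t)|^2E(-\mathcal P_\alpha)\big]+Z^{9\ell}\big(\mathcal LM^2+\sqrt Q\,M\big).$$
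The last term is $O(Q)$ by the choice of $M$. For the first term, use
$$E(x)\le e^x+2^{-\ell}(e^{2x}+e^{-2x}),\qquad2^{-\ell}\le\mathcal L^{-4},$$
and apply Lemma 9. This proves (5.1), and with it Theorem 2(b). ∎

## 6. Proof of Theorem 1

By a partition of unity and rescaling, we may assume that $W$ is supported in $[\frac12,1]$. Put
$$U=Qe^{-\lambda^4},\qquad R=e^{\lambda^3}.$$

### Step 1: shortening the approximate functional equation

This is the argument of [NSW, Proposition 3.1]. For a Dirichlet character $\psi$ and $Y\ge1$, define
$$I_\psi(Y)=\frac1{\pi i}\int_{(1)}L(\tfrac12+s,\psi)L(\tfrac12+s,\bar\psi)\,g_0(s)^2\,Y^s\,\frac{ds}s=\sum_{m,n}\frac{\psi(m)\bar\psi(n)}{\sqrt{mn}}\Phi_Y(mn).$$
Here $\Phi_Y$ is a weight of length $Y$, and $\Phi_Y(x)\ll\min(1,Y/x)$. For $\chi\in\mathcal C$, the functional equation gives $|L(\frac12,\chi)|^2=I_\chi(q_\chi)$.

The function $(Y^s-U^s)/s$ is entire, and is bounded by $|\log(Y/U)|$ on $\Re s=0$. For non-principal $\psi$, moving to that line gives
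$$I_\psi(Y)-I_\psi(U)\ll|\log(Y/U)|\int_{\mathbb R}|L(\tfrac12+it,\psi)L(\tfrac12-it,\psi)|\,e^{-t^2}dt. \tag{6.1}$$
Take $\psi=\chi$ and $Y=q_\chi$, so that $\log(Y/U)\ll\lambda^4$. Use Theorem 2(b) for $|t|\le\lambda$, and Cauchy's inequality with Theorem 2(a) for $|t|>\lambda$. We obtain
$$\sum_{\chi\in\mathcal C_j}\big(|L(\tfrac12,\chi)|^2-I_\chi(U)\big)W(q_\chi/Q)\lesssim Q\mathcal L^{5/6}. \tag{6.2}$$

### Step 2: the squarefree sieve

Let $f_1$ be the indicator function of $\alpha\equiv\pm1\pmod3$, and $f_9$ that of $\alpha\equiv\pm\omega,\pm\omega^2\pmod3$. Put $X=Q/j$. By (C4),
$$\sum_{\chi\in\mathcal C_j}I_\chi(U)W\Big(\frac{q_\chi}Q\Big)=\frac12\sum_\alpha f_j(\alpha)I_{\psi_\alpha}(U)W\Big(\frac{|\alpha|^2}X\Big)\sum_{d^2\mid\,|\alpha|^2}\mu(d). \tag{6.3}$$
We show that the terms with $d>R$ contribute $O(Q)$.

First suppose $\chi_\alpha=1$. By (2.1) there are $O(\sqrt Q)$ such $\alpha$ with $|\alpha|^2\le Q$. For each, the sum over $d>R$ has absolute value at most $R+1$, and $I_{\psi_\alpha}(U)\ll\sqrt U\mathcal L$. The contribution is $O(R\sqrt{QU}\mathcal L)=O(Q)$.

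Now suppose $\chi_\alpha=\chi\in\mathcal C$. A squarefree $d$ with $d^2\mid|\alpha|^2$ divides $k_\alpha$. So the sum over $d>R$ has absolute value at most $2^{\nu(k_\alpha)}$, and only those $\alpha$ with $R<k_\alpha\le9Q/q_\chi$ contribute. By (6.1) with $Y=1$,
$$I_{\psi_\alpha}(U)\ll4^{\nu(k_\alpha)}\mathcal L\,J_\chi,\qquad J_\chi:=1+\int_{\mathbb R}|L(\tfrac12+it,\chi)|^2e^{-t^2}dt .$$
Put $\eta=1/(2\lambda)$. In the relevant range,
$$1\le R^{-\eta}(9Q/q_\chi)^{1-\eta}k_\alpha^{-(1-2\eta)}.$$
By Lemma 4, (4.3) and a dyadic decomposition, these terms contribute
$$\lesssim R^{-\eta}\mathcal L\sum_{q_\chi\le9Q}(Q/q_\chi)^{1-\eta}J_\chi\lesssim e^{-\lambda^2/2}Q\mathcal L^2,$$
which is $O(Q)$.

For $d\le R$, the function $f_{j,d}(\alpha)=f_j(\alpha)\mathbf 1_{d^2\mid|\alpha|^2}$ is admissible mod $9d^2$. Apply Proposition 6 with $\theta=0$ and $Y=U$. The total error is $\lesssim R^{17}\mathcal L\sqrt{QU}$, which is $O(Q)$. Hence (6.3) equals
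$$\frac{\pi X}{\sqrt3}\Big(\int_0^\infty W\Big)\sum_{d\le R}\mu(d)\,\mathbb E\big[f_{j,d}(\alpha)I_{\psi_\alpha}(U)\big]+O(Q). \tag{6.4}$$

### Step 3: the main term

Let $d$ be squarefree. After conditioning on $f_{j,d}(\alpha)=1$, the variables $\psi_\alpha(p)$ are still independent, and each is still invariant in law under multiplication by $\omega$. So only terms with $m/n$ a cube survive, and
$$\mathbb E\big[f_{j,d}(\alpha)I_{\psi_\alpha}(U)\big]\ll3^{\nu(d)}d^{-2}\mathcal L .$$
We may therefore extend the sum in (6.4) to all $d$, with error $O(1)$. The completed sum is
$$\frac1{\pi i}\int_{(1)}\prod_pF_p(s)\,g_0(s)^2\,U^s\,\frac{ds}s, \tag{6.5}$$
with local factors $F_p$ that we now compute. With $x=p^{-1/2-s}$, put
$$\Theta_p(s)=\sum_{\substack{a,b\ge0\\a\equiv b\ (3)}}x^{a+b}=\frac{1+x^3}{(1-x^2)(1-x^3)} .$$

- If $p\equiv2\pmod3$, then $p^2\nmid|\alpha|^2$ means $p\nmid\alpha$. So $F_p=(1-p^{-2})\Theta_p$.
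- If $p\equiv1\pmod3$, then $v_p(|\alpha|^2)$ equals 0 with probability $(1-1/p)^2$, and equals 1 with probability $\frac2p(1-1/p)^2$. So $F_p=(1-1/p)^2(\Theta_p+2/p)$.
- If $p=3$, then $F_3=\frac29\Theta_3$ for $j=1$, and $F_3=\frac49$ for $j=9$.

Thus $\prod_pF_p(s)$ is $\zeta(1+2s)$ times an Euler product that converges absolutely for $\Re s>-\frac16$. Moving to $\Re s=-\frac1{10}$ shows that (6.5) equals
$$(\log U)\prod_p\Big(1-\frac1p\Big)F_p(0)+O(1).$$
Since $(1-1/p)\Theta_p(0)=r_p$, the product equals $\frac29r_3\mathfrak a$ for $j=1$ and $\frac8{27}\mathfrak a$ for $j=9$. Finally, $X=Q/j$ and $\log U=\mathcal L-\lambda^4$. So (6.4) equals
$$c_j\,Q\mathcal L\int_0^\infty W+O(Q\lambda^4).$$
Together with (6.2), this proves Theorem 1. ∎

## 7. Proof of Corollary 3

The summands in Theorem 1 are non-negative for $W\geq 0$. Approximating $\mathbf 1_{(1/2,1]}$ from above and below by smooth functions gives
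$$S(Q,0)-S(Q/2,0)\sim\tfrac12(c_1+c_9)Q\log Q .$$
Summing dyadically gives the first formula in (a).

Cyclic cubic fields $F$ correspond to pairs $\{\chi,\bar\chi\}\subset\mathcal C$. We have $\operatorname{disc}F=q_\chi^2$ and $\zeta_F(\frac12)=\zeta(\frac12)|L(\frac12,\chi)|^2$. This gives the second formula.

For (b), take $W\ge0$ non-zero and supported in $[\frac12,1]$. By (1.1) and Cauchy's inequality,
$$Q^2\ll S(Q,0)\cdot\#\{\chi\in\mathcal C:\ q_\chi\le Q,\ L(\tfrac12,\chi)\ne0\}.$$
Now apply (a). ∎
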